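\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\epsilon}
\newcommand{\gl}{\lambda}
\newcommand{\ga}{\alpha}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}

\title{Ordered by conductor, almost all elliptic curves are Serre curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that $X^{3/4+o(1)}$ elliptic curves over $\Q$ of conductor at most $X$ fail to be Serre curves, and that $X^{2/3+o(1)}$ of these have no rational isogeny of degree $2$ or $3$. It follows that Serre curves have density one when elliptic curves are ordered by conductor. The proof is unconditional. It uses neither Szpiro's conjecture nor a positive answer to Serre's uniformity question.
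\end{abstract}

\section{Introduction.}

The action of $G_\Q=\mathrm{Gal}(\overline\Q/\Q)$ on the torsion points of an elliptic curve $E$ over $\Q$ gives a representation
\[
\phi_E:G_\Q\rightarrow GL_2(\hat\Z).
\]
An integer $N$ is \emph{exceptional} for $E$ if $\phi_E$ is not surjective modulo $N$. Serre \cite{serre} proved that the image of $\phi_E$ has finite index unless $E$ has complex multiplication, and that it always lies in a subgroup of index two.
\begin{definition}
$E$ is a \emph{Serre curve} if $[GL_2(\hat\Z):\phi_E(G_\Q)]=2$.
\end{definition}
For the ordering by naive height $H(E)$, the frequency of Serre curves is well understood. Duke \cite{duke} proved that the curves with an exceptional prime have density zero. Grant \cite{grant} counted them asymptotically, the main term coming from the primes $2$ and $3$. Jones \cite{jones} proved that Serre curves have density one, and Radhakrishnan \cite{radha} found an asymptotic formula for the exceptions. For other families see \cite{cgj} and \cite{zywinahit}.

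Much less is known for the ordering by the conductor $N_E$. Let $\mc E(X)$ be the set of isomorphism classes of elliptic curves over $\Q$ with $N_E\le X$. One has
\begin{equation}\label{all}
X^{5/6}\ll|\mc E(X)|\ll X^{1+\e},
\end{equation}
the lower bound because $N_E\ll H(E)$, and the upper bound by Duke and Kowalski \cite{dk}. Watkins \cite{watkins} argued heuristically that almost no curve in $\mc E(X)$ has a point of order two. The difficulty is that the bound of Murty and Pasten \cite{mp},
\begin{equation}\label{height}
\log H(E)\ll N_E\log N_E,
\end{equation}
allows a curve in $\mc E(X)$ to have exponentially large coefficients. Accordingly, the counts by conductor of Shankar, Shankar and Wang \cite{ssw} and of Xiao \cite{xiao} concern restricted families. The recent counts of curves with prescribed torsion in \cite{torsion} either restrict the height or assume a consequence of Vojta's conjecture. (Proofs of that conjecture and of Serre uniformity have just been announced, see \cite[\S1.4]{turcas}. We make no use of them.)

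In this paper we determine the exponent of growth of the number of non-Serre curves in all of $\mc E(X)$, and so extend the theorem of Jones to the ordering by conductor.

\section{Acknowledgment.}

We adapt several known methods. Section \ref{points} uses the approximation classes of Mahler and Evertse, Laurent's interpolation determinants, and Shorey's observation that bounds for linear forms in logarithms improve for numbers close to $1$ (see \cite{wald} for the last two). Section \ref{belyi} uses Mumford's gap principle in the form given to it by Looper, Silberman and Wilms and by Yu, Yuan and Zhou \cite{yyz}, together with the polynomials of Kabatiansky and Levenshtein. The amplifier in section \ref{congruences} is that of \cite{dk}. Sections \ref{noisogeny} and \ref{isogeny} use Heath-Brown's $p$-adic determinant method and his square sieve.

\section{Statement of Results.}

Let $\mc N(X)$ be the set of $E\in\mc E(X)$ which are not Serre curves, and let $\mc N'(X)\subset\mc N(X)$ consist of those with no rational isogeny of degree $2$ or $3$.
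\begin{theorem}\label{main}
For every $\e>0$ and all large $X$,
\[
X^{3/4}\ll|\mc N(X)|\ll_\e X^{3/4+\e}.
\]
\end{theorem}
\begin{theorem}\label{second}
For every $\e>0$ and all large $X$,
\[
X^{2/3}\ll|\mc N'(X)|\ll_\e X^{2/3+\e}.
\]
\end{theorem}
Together with \eqref{all}, these give
\begin{corollary}
Ordered by conductor, almost all elliptic curves are Serre curves:
\[
\frac{|\mc N(X)|}{|\mc E(X)|}\ll_\e X^{-1/12+\e}.
\]
Among the non-Serre curves, all but a proportion $O_\e(X^{-1/12+\e})$ have a rational isogeny of degree $2$ or $3$.
\end{corollary}
The minimal discriminant satisfies $N_E\le|\Delta_E|\ll H(E)$. Hence Theorem \ref{main} also gives density one for the ordering by discriminant, and it contains the density theorem of \cite{jones}. Both exponents are best possible. We do not, however, remove the factors $X^\e$ or obtain asymptotic formulas.

Section \ref{reduction} reduces the upper bounds to counting points on modular curves. Sections \ref{points}, \ref{belyi} and \ref{congruences} develop three tools which replace Szpiro's conjecture and Serre uniformity. We prove the upper bounds in sections \ref{noisogeny} and \ref{isogeny}, and section \ref{lower} exhibits two families which give the lower bounds.

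\section{Reduction to modular curves.}\label{reduction}

From now on $\e>0$ is small and fixed, and $X$ is large in terms of $\e$. Implied constants may depend on $\e$, except that those in the expression $X^{O(\e)}$ are absolute. For a place $v$ of a number field $L$, the absolute value $|\cdot|_v$ extends the usual one on $\Q_v$, and $d_v=[L_v:\Q_v]/[L:\Q]$. We write $h$ for the absolute logarithmic height, and $\|\mf a\|=(N\mf a)^{1/[L:\Q]}$.

Suppose that $L$ has bounded degree and $n\le X^{O(1)}$. Then $O(\log X/\log\log X)$ places divide $n$, and the following two facts hold.
\begin{itemize}
\item[(F1)] There are $X^{o(1)}$ elements $\xi\in L$ such that $\xi$ and $1-\xi$ are units outside $n$. Indeed, by Evertse \cite{evertse} the $S$-unit equation has at most $3\cdot7^{[L:\Q]+2|S|}$ solutions.
\item[(F2)] There are $X^{o(1)}$ integral ideals of norm $X^{O(1)}$ composed of primes dividing $n$, by Rankin's trick.
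\end{itemize}

For $j\in\Q-\{0,1728\}$, let $M(j)$ be the product of the primes $p\ge5$ with $v_p(j)<0$. Let $R(j)$ be the product of the primes $p\ge5$ such that $v_p(j)$ is positive and prime to $3$, or $v_p(j-1728)$ is positive and odd. Some curve $E_j$ of invariant $j$ has conductor $2^a3^bR(j)^2M(j)$, with $a\le8$ and $b\le5$. The conductor of its twist by a square-free $d$ is divisible by $R(j)^2M(j)$, and by $p^2$ for each $p\mid d$ prime to $6R(j)M(j)$. Thus
\begin{equation}\label{twists}
|\{E\in\mc E(X):j(E)=j\}|\ll X^{\e}\left(\frac{X}{R(j)^2M(j)}\right)^{1/2}.
\end{equation}
In the same way, $\mc E(X)$ contains $O(X^{1/2+\e})$ curves with CM.

\begin{lemma}\label{trivial}
Fix an integer $c_0\ge1$. There are $O(Y^{1+\e})$ pairs $(n,\mc A)$ with $n\le Y$ square-free and $\mc A$ a cubic \'etale $\Q$-algebra unramified outside $c_0n$. There are $O(Y^{1+\e})$ values of $j$ with $R(j)M(j)\le Y$.
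\end{lemma}
\begin{proof}
We follow \cite{dk}. The quadratic resolvent of $\mc A$ has discriminant $D\mid8c_0n$. Given $n$ and $D$, class field theory leaves $Y^{o(1)}h_3(D)$ algebras, where $h_3(D)$ is the order of the $3$-torsion of the class group. The Davenport--Heilbronn theorem gives $\sum_{|D|\ll Y}h_3(D)Y/|D|\ll Y\log 2Y$. For the second claim, take the $2$-division algebra of $E_j$ and apply (F1) to a Legendre parameter of $E_j$.
\end{proof}

\begin{lemma}\label{list}
Apart from finitely many values, the invariant $j$ of a non-Serre curve without CM is of one of the following types.
\begin{itemize}
\item[(a)] It comes from a rational point of $X_0(2)$ or $X_0(3)$.
\item[(b)] $v_p(j)$ is even for every $p\mid M(j)$.
\item[(c)] It comes from a rational point of one of the genus zero curves $X_{ns}^+(3)$, $X_0(5)$, $X_{ns}^+(5)$, $X_{S_4}(5)$, $X_0(7)$, $X_s^+(7)$, $X_{ns}^+(7)$, $X_0(13)$, or of Elkies' genus zero curve $X_9$ of level $9$.
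\item[(d)] It comes from a rational point of $X_{ns}^+(\ell)$ for a prime $\ell\ge11$.
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma 5 of \cite{jones}, a non-Serre curve is exceptional at $8$, at $9$ or at a prime, or else the square-free part of $\Delta_E$ divides $6$. The last case is of type (b). By \cite{dok}, a curve which is exceptional at $8$ has a point of order two, or has $\Delta_E\in\{\pm1,\pm2\}\Q^{*2}$, or has $j=-4t^3(t+8)$ with $t\in\Q$. These are of type (a) or (b). A curve exceptional at $9$ but not at $3$ comes from $X_9$ by \cite{elkies}. For odd exceptional primes the list is that of \cite[\S1]{zywina}, which rests on theorems of Mazur, Serre and Bilu--Parent--Rebolledo. Faltings' theorem disposes of $X_s^+(13)$ and $X_{S_4}(13)$.
\end{proof}

By \eqref{twists} and a dyadic decomposition, both upper bounds follow from the next statement.
\begin{proposition}\label{jcount}
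Let $R_0,M\ge1$ and $X=R_0^2M$. Among the non-CM values $j$ with $R_0/2<R(j)\le R_0$ and $M(j)\le M$, at most $X^{3/4+O(\e)}$ are of type (a), and at most $X^{2/3+O(\e)}$ are of type (b), (c) or (d).
\end{proposition}

\section{Points of large height with few bad primes.}\label{points}

Here we show that a solution of large height to a unit equation is nearly determined by a part of its set of bad primes. Throughout, $L$ has degree at most $24$ and discriminant $X^{O(1)}$.

\subsection{A linear form in logarithms.}

Put $\kappa_v=p^{-2}$ if $v$ lies over the prime $p$, and $\kappa_v=X^{-8}$ if $v$ is infinite.
\begin{lemma}\label{logs}
Given $s\ge0$ and $c\ge1$, there is a constant $C$ such that the following holds for large $X$. Let $V$ be a finite set of places, and let $u_v>0$ satisfy $\sum_{v\in V}d_vu_v\ge c^{-1}\log X$. Let $\ga_1,\dots,\ga_s\in L^*$ be multiplicatively independent and of height at most $c\log X$. Let
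\[
\gamma=\delta\ga_1^{k_1}\cdots\ga_s^{k_s},
\]
where $\delta\in L^*$, $h(\delta)\le D\log X$, $1\le D\le X^3$, and the integers $k_i$ satisfy $|k_i|\le X^3$. If
\[
|\ga_i-1|_v\le\kappa_ve^{-u_v}\quad\text{and}\quad|\gamma-1|_v\le\kappa_ve^{-CDu_v}
\]
for all $i$ and all $v\in V$, then $\gamma=1$.
\end{lemma}
\begin{proof}
Suppose $\gamma\neq1$. Being so near to $1$, it is not a root of unity. We choose large integers $c_1$, $c_2$, $C$ in this order, and implied constants depend only on $s$ and $c$. Put $N=c_2\lceil D\rceil$, and consider
\[
\Sigma=\{(\mathbf n-n_0\mathbf k,\ \delta^{n_0}\ga^{\mathbf n}):0\le n_0<c_2,\ 0\le n_1,\dots,n_s<N\}.
\]
If two index vectors give the same second coordinate, then $\gamma^a=\ga^{\mathbf k'}$ with $0<a<c_2$ and $0\neq\mathbf k'=O(c_2X^3)$. Say $k_s'\neq0$. In this case we take instead
\[
\Sigma=\{((n_i-n_sk_i'/k_s')_{i<s},\ \ga^{\mathbf n}):0\le n_1,\dots,n_s<N\}.
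\]
We then also lower $u_v$ by $(CD)^{-1}\log|1/k_s'|_v$ at the finite places, and drop the places where it is no longer positive. This keeps $\sum d_vu_v\gg\log X$.

In both cases $\Sigma\subset\Q^{s'}\times L^*$ has at least $c_2N^{s'}$ elements, with distinct second coordinates, where $s'=s$ or $s-1$. Let $\ell_v(z)=\sum z_i\log\ga_i$ in $L_v$. For $(z,y)\in\Sigma$, the difference $\log y-\ell_v(z)$ is $n_0\log\gamma$ in the first case and $(an_s/k_s')\log\gamma$ in the second. Hence every sum or difference $(z,y)$ of $O(1)$ elements of $\Sigma$ satisfies
\begin{gather*}
h(z)\ll\log X,\qquad h(y)\ll N\log X,\\
|\ell_v(z)|_v\le\kappa_v'e^{-u_v},\qquad|\log y-\ell_v(z)|_v\le\kappa_v'e^{-CDu_v}\qquad(v\in V),
\end{gather*}
where $\kappa_v'=\kappa_v$ at finite places and $\kappa_v'=X^{-1}$ at infinite ones.

Set $T=c_1N$, $b=c_1T$ and $T'=2(1+c_1s)$. We use Philippon's zero estimate \cite[Theorem 5.1]{wald}. It says that if $\Sigma'\subset\C^r\times\C^*$ contains the identity, $r\le s$, and a nonzero polynomial of degree $\le T$ in $z$ and $<T'$ in $y$ vanishes on all sums of $r+1$ elements of $\Sigma'$, then one of two things happens, with $c_3=c_3(s)\ge1$. Either $\Sigma'$ meets at most $c_3T^{r-\dim W}$ cosets of $W\times\C^*$ for a proper subspace $W$, or it meets at most $c_3T^rT'$ cosets of $W\times\{1\}$ for some subspace $W$.

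Choose an affine subspace $W_0$ which maximizes $|\Sigma\cap(W_0\times\C^*)|/(2c_3T)^{\dim W_0}$, and let $r$ be its dimension. Translate $\Sigma\cap(W_0\times\C^*)$ to a set $\Sigma'$ containing the identity, and use $r$ of the $z_i$ as coordinates. Maximality excludes the first alternative. The second is excluded for large $c_2$, since $|\Sigma'|\ge c_2(2c_1c_3)^{-s}T^r$. So there is a nonzero determinant $\Delta$ of size $m=T'\binom{T+r}{r}$, each row of which lists the monomials $z^{\mathbf a}y^l$ ($|\mathbf a|\le T$, $l<T'$) at one of these sums.

Let $v\in V$ and take $CD\ge b$. Then $y^l$ differs by at most $e^{-bu_v}$ from the Taylor polynomial of degree $<b$ of $\exp(l\,\ell_v(z))$. The polynomials $z^{\mathbf a}\ell_v(z)^i$ with $|\mathbf a|\le T$ and $i<b$ span a space of dimension at most
\[
\binom{T+r}{r}\left(1+\frac{br}{T}\right)\le\frac m2.
\]
Thus over $L_v$ our matrix is a matrix of rank at most $m/2$ plus an error, whose rows are bounded by $e^{-bu_v}\max(1,|z|_v)^T$. Expanding by rows gains a factor $e^{-mbu_v/2}$ over the trivial bound for $|\Delta|_v$. The product formula now gives
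\[
b\log X\ll(T+T'N)\log X+\log m.
\]
This says $c_1^2\ll c_1$, which is false for large $c_1$.
\end{proof}

The numbers $\ga_i$ will come from the box principle in the following form.
\begin{lemma}\label{box}
Let $\mc A$ be an \'etale $\Q$-algebra of bounded degree $d$ and discriminant $D_{\mc A}$. Let $f\ge1$ be an integer, $0<\rho\le1/2$ and $Y\ge1$. The ideals prime to $f$ with $|\log N\mf a|\le Y$ fall into $O(|D_{\mc A}|^{1/2+\e}(f/\rho)^dY)$ classes, such that the quotient of two ideals of a class has a generator which is $1$ modulo $f$ and within $\rho$ of $1$ at each infinite place.
\end{lemma}
\begin{proof}
For a field, this is a covering of the id\`ele classes of logarithmic norm at most $Y$ by translates of a neighborhood of $1$. Their number is bounded by comparing volumes, since class number times regulator is $O(|D_{\mc A}|^{1/2+\e})$. For a product of fields we only claim, and only use, the statement for ideals supported on a single factor, where it follows from the case of a field.
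\end{proof}

\subsection{Removable divisors.}

Fix a set $\mc C\subset\PP^1(\overline\Q)$ of $\nu\in\{3,4\}$ points, one of them $\infty$. Fix a multiple $c_0$ of $6$ such that these points stay distinct modulo all primes not dividing $c_0$. Assume that they are defined over $L$. For $\xi\in L-\mc C$ put
\[
\gl_{a,v}(\xi)=\log^+|\xi-a|_v^{-1}\quad(\infty\ne a\in\mc C),\qquad\gl_{\infty,v}(\xi)=\log^+|\xi|_v.
\]
For each $a\in\mc C$ and for $\xi\neq\xi'$, the product formula gives
\begin{gather}
\sum_vd_v\gl_{a,v}(\xi)=h(\xi)+O(1),\label{first}\\
\sum_vd_v\sum_{a\in\mc C}\min(\gl_{a,v}(\xi),\gl_{a,v}(\xi'))\le h(\xi)+h(\xi')+O(1).\label{liouville}
\end{gather}
For a place $q$ of $\Q$ let $\gl_q=\sum_{v\mid q}\sum_ad_v\gl_{a,v}$. The \emph{weight} of $q$ is $\gl_q/((\nu-2)h(\xi))$, and the weight of a square-free integer is the sum of the weights of its primes. The \emph{support} of $\xi$ is the product of the primes $q\nmid c_0$ with $\gl_q>0$. If $\xi\equiv\xi'$ modulo a prime $q\nmid c_0$ outside both supports, then $\log q$ may be added to the left side of \eqref{liouville}.

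We only consider points $\xi$ with support at most $X$ and $h(\xi)\le X^2$. Such a point is \emph{high} if $h(\xi)>K\log X$, where $K$ is a large constant, and \emph{low} otherwise. A prime is \emph{large} if it exceeds $X^\e$, and \emph{small} otherwise.

\begin{definition}
A divisor $F$ of the support of a high point is \emph{removable} if
\begin{itemize}
\item[(i)] $F$ has weight at most $1-\e$, or
\item[(ii)] all primes of $F$ are large, and the places not dividing $F$ have total weight at least $\e/10$.
\end{itemize}
\end{definition}
\begin{proposition}\label{remove}
If $K$ is large enough in terms of $\e$, then for each $n\le X$ there are $O(X^\e)$ high points whose support is $n$ times a removable divisor.
\end{proposition}
\begin{proof}
Let $S$ be the set of places dividing $c_0n\infty$, and let $\theta>0$ be a small constant. At a cost of $O(\log X)$ cases, assume $H\le h(\xi)\le(1+\theta)H$. Round each $d_v\gl_{a,v}$ with $v\in S$ down to a multiple $d_v\gl^0_{a,v}$ of $\theta H/(4|S|)$. The total error is at most $\theta H$, and there are $e^{O(|S|)}=X^{o(1)}$ rounded vectors. We fix one.

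In case (i), \eqref{first} gives $\sum_{a,v}d_v\gl^0_{a,v}\ge(2+\e-\theta)H-O(1)$. By \eqref{liouville} there is then at most one point.

In case (ii), suppose that more than $X^{\e/2}$ points remain. After a fractional linear change of coordinate we may assume that $0,1,\infty\in\mc C$ and $\sum_{v\in S}d_v\gl^0_{1,v}\ge\e H/50$. Put
\[
u_v=\frac{\log X}{H}(\gl^0_{1,v}+2\log\kappa_v),\qquad V=\{v\in S:u_v>0\}.
\]
For large $K$ we have $\frac{\e}{60}\log X\le\sum_Vd_vu_v\le2\log X$.

Outside $S$, write $(\xi)=\prod_{i\le s}\p_i(\xi)^{e_i(\xi)}$ with $s\le24/\e$. At a cost of $(\log X)^{O(1)}$ cases, fix $s$ and integers $k_i$ with $|e_i(\xi)-k_i|\le\theta|e_i(\xi)|$. By the Erd\H os--Rado sunflower lemma we may keep $X^{\e'}$ of the points, with $\e'>0$ depending only on $\e$, so that each index $i$ is of one of two kinds. Either $\p_i(\xi)$ is the same for all $\xi$, or, for every $\xi$, it occurs in no other point. Call $i$ \emph{moving} in the second case.

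Let $t$ be a large constant, independent of $\theta$ and $K$. We apply Lemma \ref{box}, with $f$ and $1/\rho$ of size $X^{O(1)}$, to the products of the $\p_i(\xi)$ over sets of $t$ points. There are more such sets than tuples of classes. So there are two of them, $I\neq I'$, such that for every moving $i$
\[
\prod_{\xi\in I}\p_i(\xi)\Big/\prod_{\xi\in I'}\p_i(\xi)=(\ga_i),
\]
with $|\ga_i-1|_v\le\kappa_ve^{-u_v}$ on $V$ and $|\ga_i-1|_v\le X^{-8}$ at all infinite places. If no index is moving, take $t=1$ instead. The $\ga_i$ are multiplicatively independent and have height $O(t\log X)$. Let
\[
\gamma=\prod_{\xi\in I}\xi\Big/\prod_{\xi\in I'}\xi,\qquad\delta=\gamma\prod_i\ga_i^{-k_i}.
\]
Then $\gamma\ne1$, and $|\gamma-1|_v\le\kappa_ve^{-u_vH/\log X}$ on $V$. Since $\log|\xi|_v=\gl_{\infty,v}-\gl_{0,v}$, our approximations give $h(\delta)\ll t\theta H+t$. This contradicts Lemma \ref{logs} once $\theta$ is small and $K$ is large.
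\end{proof}

\begin{lemma}\label{blocks}
Let $B$ divide the support of a high point and have weight at most $g+\e$, where $g\in\{2,3\}$. If the product of the large primes of $B$ is removable, then $B$ has a removable divisor $F\ge B^{1/g}X^{-O(\e)}$.
\end{lemma}
\begin{proof}
List the small primes $q\mid B$ in increasing order of $\gl_q/\log q$. We fill $g$ blocks in turn, the first of which initially holds the large primes of $B$. Add the next prime to the current block if its weight stays at most $1-\e$. Otherwise discard that prime and pass to the next block. Every block is removable. If primes are left at the end, their weight is at most $(g+1)\e$, while the earlier small primes have weight more than $1-\e$. By the ordering, their product is $X^{O(\e)}$. Take $F$ to be the block of largest product.
\end{proof}

\section{Rational points on Belyi curves.}\label{belyi}

The bound of \cite{yyz} for a curve of genus $g$ and rank $r$ has the shape $g^{O(1+r/g)}$. For our curves we need $r/g^2$ in the exponent.

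\begin{proposition}\label{mumford}
Let $C$ be a curve of genus $g\ge6$ over a number field $L$, whose Jacobian has rank $r$ over $L$. Let $\pi:C\to\PP^1$ be a map of degree $d$ over $L$, unramified outside $0,1,\infty$. For $T\ge2$,
\[
|\{P\in C(L):h(\pi(P))\le T\}|\le d^{O(1)}g^{O(r/g^2)}\log T,
\]
with absolute implied constants.
\end{proposition}
\begin{proof}
We ignore the points over $0,1,\infty$. Let $(\,,)$ be Zhang's admissible pairing \cite{zhang}, divided by the degree of a field of semistable reduction. Put $x_P=P-\omega/(2g-2)$ and $e=(\omega,\omega)/(2g-2)^2$. The $x_P$ lie in a Euclidean space of dimension $r$ under the N\'eron--Tate pairing $\langle x,x'\rangle=-(x,x')$. The adjunction formula $(P,P)=-(P,\omega)$ gives
\begin{equation}\label{identity}
\langle x_P,x_Q\rangle+(P,Q)=\frac{|x_P|^2+|x_Q|^2}{2g}-\Big(1-\frac1g\Big)e.
\end{equation}
One has $(\omega,\omega)\ge\frac{g-1}{2g+1}10^{-7}g^{-5/3}$, by the inequalities for the $\varphi$-invariant in \cite[\S1.4, \S1.6]{yyz}. Since $g\le d$, we get $e\ge d^{-O(1)}$.

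\textbf{Step 1}: There are vectors $y_P$ in a Hilbert space such that
\begin{equation}\label{psd}
|y_P|\le d^{O(1)},\qquad\langle y_P,y_Q\rangle\le(P,Q)+e/4\quad(P\neq Q).
\end{equation}
We construct them place by place. At a finite place, the local term of $(P,Q)$ is a nonnegative intersection number plus the Green function of the reduction graph. The latter is a positive semidefinite kernel, bounded on the diagonal by the number of nodes of the fiber. The weighted sum of these numbers over all finite places is at most $5\cdot10^8g^2d^5$, by Javanpeykar \cite[Theorem 1.1.1]{jav}.

At an infinite place the local term is the Arakelov Green function $G(x,y)\sim-\log|x-y|$, which has mean zero for the Arakelov measure $\mu$. The energy $I(\sigma,\sigma')=\iint G\,d\sigma\,d\sigma'$ is positive semidefinite. Cover $\PP^1(\C)$ by three fixed open discs, each containing just one of $0,1,\infty$. Their preimages are at most $3d$ unit discs, on which $\pi$ is a power of the coordinate $z$. Each $x\in C(\C)$ lies at distance $\gg1/d$ from the boundary of one of these charts. Let $\sigma_x$ be the uniform measure on the circle of radius $\rho=d^{-c}$ about $x$ in this chart, with $c$ a large constant. Near $x$ the density of $\mu$ is $O(d^2)$, by the mean value inequality for holomorphic forms. Since $G$ is superharmonic up to $\mu$,
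\[
I(\sigma_x,\sigma_y)\le G(x,y)+O(d^2\rho^2)\le G(x,y)+\min(1,e/4).
\]
Let $f$ have Dirichlet integral $1$. By Poincar\'e's inequality, its mean over $\sigma_x$ is within $d^{O(1)}$ of its mean over the chart. Two charts which meet share a sheet over a fixed disc, on which both coordinates have distortion $d^{O(1)}$. So the means over these charts also differ by $d^{O(1)}$. As $C(\C)$ is connected, $\sigma_x-\sigma_y$ has energy $d^{O(1)}$ for all $x,y$. Choosing $y$ with $G(x,y)\le0$, we find $I(\sigma_x,\sigma_x)\le d^{O(1)}$. This proves \eqref{psd}.

\textbf{Step 2}: The $x_P$ lie in a set of diameter $(dT)^{O(1)}$. Let $t=\pi(P)$ and $\rho_v=c_v\min(1,|t|_v,|t-1|_v)$. Here $c_v=1/2$ at infinite places, $c_v=p^{-d}$ over primes $p\le d$, and $c_v=1$ otherwise. The branch of $\pi^{-1}$ through $P$ converges on the open disc of radius $\rho_v$ about $t$. At finite places this is the theorem of Dwork and Robba \cite[Theorem 3.1]{dr}, by which the radius lost in an \'etale cover of a disc of degree $d$ is at most a factor $dp^{1/(p-1)}$, and none is lost if $p>d$.

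Let $\bar P$ be the adelic divisor whose Green function is $\log(\rho_v/|\pi-t|_v)$ on the lifted disc and $0$ elsewhere. Let $\bar D=d^{-1}\pi^*(\infty,\log^+|\cdot|)$. Then
\[
\bar P^2=\sum_vd_v\log\rho_v,\qquad\bar D^2=0,\qquad\bar P\cdot\bar D\le(h(t)+\log2)/d.
\]
The arithmetic Hodge index theorem \cite{yz} gives $|P-D|^2\le-(\bar P-\bar D)^2\ll T+d^2$, as required.

\textbf{Step 3}: Put $\tilde x_P=(x_P,\sqrt e/2)$. By Step 2 the lengths $|\tilde x_P|\ge d^{-O(1)}$ lie in $O(\log dT)$ dyadic ranges. Suppose that $m$ points lie in one range. Let $t_{PQ}$ and $G_{PQ}$ be $\langle\tilde x_P,\tilde x_Q\rangle$ and $\langle y_P,y_Q\rangle$ divided by $|\tilde x_P||\tilde x_Q|$. By \eqref{identity} and \eqref{psd},
\[
t_{PQ}+G_{PQ}\le\frac5{4g}\quad(P\neq Q),\qquad G_{PP}\le d^{O(1)}.
\]
Let $n=r+g^2$ and $k=\lceil36n/g^2\rceil\le n$. Let $p_0=1,p_1,\dots$ be the orthonormal Gegenbauer polynomials of the sphere in $\mathbb R^n$. The matrices $(p_i(t_{PQ}))$ are positive semidefinite, and
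\[
tp_i=a_{i+1}p_{i+1}+a_ip_{i-1},\qquad a_i^2=\frac{i(i+n-3)}{(2i+n-2)(2i+n-4)}.
\]
The largest zero $s$ of $p_{k+1}$ is the top eigenvalue of the corresponding tridiagonal matrix, so $s\ge a_k\ge2/g$. Let $F(t)=\sum_{i\le k}p_i(s)p_i(t)$. All of these $p_i(s)$ are positive, and $(t-s)F(t)=a_{k+1}p_k(s)p_{k+1}(t)$. Hence $F-1$, $(t-s)F$ and $G$ give positive semidefinite matrices, and so do their entrywise products. Therefore
\[
\frac{3m^2}{4g}\le\sum_{P,Q}\Big(t_{PQ}+G_{PQ}-\frac5{4g}\Big)F(t_{PQ})^2\le m\,d^{O(1)}F(1)^2.
\]
Finally $F(1)\le\sum_{i\le k}p_i(1)^2\le\binom{n+k}{k}\le g^{2k}$.
\end{proof}

\subsection{Fermat curves.}

\begin{lemma}\label{fermat}
There is a constant $n_0$ with the following property. Let $L$ be as in section \ref{points}, and let $a,b\in L^*$ be units outside an integer $O(X)$. Let $n$ be a prime power with $n_0<n\le(\log X)^{O(1)}$. Then $ax^n+by^n=1$ has $O(X^\e)$ solutions in $L$ with $h(ax^n)\le X^2$.
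\end{lemma}
\begin{proof}
Let $n$ be a power of $\ell$ and let $J$ be the Jacobian, of dimension $g=(n-1)(n-2)/2$. We bound its rank by descent (compare \cite{ellenberg}). The homology of a Fermat curve is generated by one commutator as a module over $\Z[\mu_n^2]$. So $J[\ell]$ is cyclic over the local ring $\F_\ell[\mu_n^2]$, and over $L(\mu_n)$ the Galois group acts through units of this ring. All composition factors are therefore one character, whose square is trivial by the Weil pairing.

Thus the composition factors are trivial over a field $L'$ of degree $O(n)$ and logarithmic discriminant $O(n\log X)$. Let $S$ consist of the places of $L'$ which divide $\ell\infty$ or at which $a$ or $b$ is not a unit. By Kummer theory $H^1(G_{L',S},\F_\ell)$ has dimension $\ll|S|+\log h_{L'}\ll n\log X$. Hence $r\le\dim H^1(G_{L',S},J[\ell])\ll gn\log X$. Proposition \ref{mumford}, with $\pi=ax^n$, gives the bound $X^{O(\log n/n)+o(1)}$.
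\end{proof}

\subsection{Non-split Cartan curves.}

\begin{lemma}\label{rank}
The Jacobian of $X_{ns}^+(\ell)$ has rank $r\le\ell^{4+o(1)}$ over $\Q$.
\end{lemma}
\begin{proof}
Let $N=\ell^2$. By Chen \cite{chen}, the Jacobian is isogenous to the part of $J_0(N)$ belonging to the newforms $f$ of level $N$ fixed by $w_N$. Let $g$ be their number. Then $r=\sum_fr_f$, where $r_f$ is the dimension of $A_f(\Q)\otimes\Q$ over the Hecke field.

Let $q$ be a power of $3$, and let $\chi$ run over the even primitive characters modulo $q$. Use the approximate functional equation for $L(f,\chi,1)$, with sums of lengths $Y_1=N^{1/2}q^{3/2}$ and $Y_2=N^{1/2}q^{1/2}$. The sum $\sum_\chi\chi(n)$ vanishes unless $n\equiv\pm1\bmod q/3$. Summing the root numbers $\pm\chi(N)\tau(\chi)^2/q$ against $\bar\chi(n)$ gives Kloosterman sums, of size at most $q^{1/2+o(1)}$. Hence
\[
\sum_\chi(L(f,\chi,1)-1)\ll(Nq)^{o(1)}\big(Y_1^{1/2}+q^{1/2}Y_2^{1/2}\big)\ll(Nq)^{o(1)}N^{1/4}q^{3/4}.
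\]
So we can fix $q=N^{1+o(1)}$ with $\sum_\chi L(f,\chi,1)\neq0$ for every $f$.

Let $\Lambda$ be the largest torsion-free quotient of $H_1(X_0(N),\Z)$ in which the images of $U_\ell$, $1-w_N$ and $1-\iota$ vanish, $\iota$ being complex conjugation. No nonzero oldform is both killed by $U_\ell$ and fixed by $w_N$. So $\Lambda$ has rank $g$, and carries one Hecke eigenfunctional $\varphi_f$ for each $f$. Put
\[
\theta_\chi=\sum_{a\bmod q}\bar\chi(a)\{0,a/q\},\qquad\theta=\sum_\chi\tau(\chi)\theta_\chi.
\]
By Birch's formula, $\varphi_f(\theta)\neq0$ for all $f$. Choose $n_1,\dots,n_g\le N$ prime to $\ell$ with $\det(a_{n_i}(f))\neq0$, and let $D(x)=\det_\Lambda(T_{n_1}x,\dots,T_{n_g}x)$. Then $D(x)=c\prod_f\varphi_f(x)$ with $c\neq0$, and $D(\theta)$ is a nonzero algebraic integer.

All conjugates of $D(\theta)$ are $N^{O(N)}$. To see this, present $\Lambda$ as a quotient of the lattice of cycles in the free group on the $O(N)$ Manin symbols. By continued fractions, the $T_{n_i}\{0,a/q\}$ lift to vectors of length $N^{O(1)}$, and such vectors span the kernel of the presentation over $\Q$. Hadamard's inequality and multilinearity give the claim.

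Now let $v$ be any extension of the $3$-adic valuation to $\overline\Q$, and scale each $\varphi_f$ to be primitive at $v$. Some $v$-integral $x$ makes every $\varphi_f(x)$ a unit, so $v(c)\ge0$. Let $\ga$ be a root of $x^2-a_3(f)x+3$ with $v(\ga)\le1/2$. Let $\mc L(T)$ be the $3$-adic $L$-function formed with $\varphi_f$ and $\ga$, as in \cite{mtt}. Kato \cite[Theorem 18.4]{kato} proved that its order at $T=0$ is at least the corank of the Selmer group of $f$, and so at least $r_f$.

The class $(T_2-3)\{0,\infty\}$ is integral. So, with $b_f=v(a_2(f)-3)$, the distribution defining $\mc L$ has valuation at least $-(m+1)/2-b_f$ on the residue classes modulo $3^m$. It follows that $v(\mc L(T))\ge-b_f-O(\log q)$ on the disc $v(T)\ge1/q$. Each $\chi$ corresponds to a point with $v(T)=9/(2q)$, where $\mc L(T)=\ga^{-\log_3q}\varphi_f(\theta_\chi)$. Schwarz's lemma gives
\[
v(\varphi_f(\theta))\ge r_f/q-b_f-O(\log q).
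\]
Since $\prod_f(a_2(f)-3)$ is a nonzero integer of size at most $6^g$, we have $\sum b_f\ll g$. Thus $v(D(\theta))\ge r/q-O(N\log N)$ for every $v$. Taking norms, $r\ll qN\log N$.
\end{proof}

\section{Congruences modulo large primes.}\label{congruences}

\begin{proposition}\label{modular}
There is a constant $A=A(\e)$ with the following property. Let $R,m\le X$. There are at most $RmX^{O(\e)}$ non-CM values $j$, with $R(j)=R$, $m\mid M(j)$ and $R^2M(j)\le X$, for which some prime $\ell>(\log X)^A$ divides $v_p(j)$ for all $p\mid M(j)/m$.
\end{proposition}
\begin{proof}
Let $E=E_j$ and $y=\frac13(\log X)^A$. For primes $p\le y$ not dividing $6Rm$, let $b_p=a_p(E)$ if $E$ has good reduction, and $b_p=(p+1)a_p(E)$ otherwise. Then $b_p$ is the least absolute residue of the trace of Frobenius on $E[\ell]$. We first show that there are $RmX^{o(1)}$ possible sequences $(b_p)$.

The representation $E[\ell]$ is irreducible by Mazur's theorem. Let $N_1=2^83^5m$, and suppose first that $\ell\nmid R$. By modularity and Ribet's theorem \cite{ribet}, $E[\ell]$ arises from a newform $f$ of weight $2$, trivial character and level dividing $N_1R^2$, modulo a prime $\mf l$. At $q\mid R$, inertia acts on $E[\ell]$ through two inverse characters of order $3$, $4$ or $6$. So the inertial type of $f$ at $q$ is $\psi_q\oplus\psi_q^{-1}$, where $\psi_q$ lifts one of them and has order dividing $q\pm1$. The local component of $f$ then contains the irreducible representation $\sigma(\psi_q)$ of $PGL_2(\F_q)$ attached to $\psi_q$, of dimension at most $q+1$. Hence the eigenvalues of $f$ occur in
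\begin{equation}\label{cohomology}
H^1\Big(\Gamma_0(N_1),\bigotimes_{q\mid R}\sigma(\psi_q)\Big),
\end{equation}
which has dimension at most $RmX^{o(1)}$.

\textbf{Case 1}: $\ell\nmid\prod_{q\mid R}q(q^2-1)$. Each $\psi_q$ has order $3$, $4$ or $6$. So $f$ lies in a Galois-stable set of $RmX^{o(1)}$ forms which is independent of $\ell$. If all the $a_p(f)$ in our range are rational, then $b_p=a_p(f)$. If some $a_p(f)$ is irrational, then $\mf l$ divides $\prod_{|b|\le y+1}(a_p(f)-b)\neq0$. This leaves $O([\Q(f):\Q]\,y\log y)$ choices of $\mf l$, each of which determines $(b_p)$. Now sum over Galois orbits.

\textbf{Case 2}: $\ell\mid\prod_{q\mid R}q(q^2-1)$. There are $O(\log X)$ such primes, so we fix one. For $q\neq\ell$, the Brauer character of $\sigma(\psi_q)$ depends only on the reduction of $\psi_q$. If $\ell\nmid R$, the eigenvalues of $E[\ell]$ therefore occur in \eqref{cohomology} with coefficients in one of $X^{o(1)}$ semisimplified reductions. This leaves $RmX^{o(1)}$ systems of eigenvalues.

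If $\ell\mid R$, a cyclotomic twist of $E[\ell]$ arises from a newform of weight $2\le k\le\ell+1$, trivial character and level dividing $N_1(R/\ell)^2$, by \cite{edix} and \cite{diamond}. The twist and the weight are determined, up to $O(1)$ choices, by the characters of tame inertia at $\ell$. There are $O(1)$ choices for these by Raynaud's theorem, because $E$ acquires good reduction over an extension of ramification index at most $6$. We argue as before, with $\mathrm{Sym}^{k-2}$ in place of $\sigma(\psi_\ell)$.

Now fix the sequence $(b_p)$. It determines which of the primes $p$ are good, and all but $O(\log X)$ are. For good $p$, one of $b_p/\sqrt p$ and $b_p^2/p-1$ has absolute value at least $1/2$. These are the $p$-th coefficients of the automorphic representation of $E$ and of its symmetric square. Let $\Pi$ be the set of the former, or of the latter, as $E$ varies, chosen so that the coefficients are at least $1/2$ in absolute value on a set $\mc P$ of $\gg y/\log y$ good primes. By \cite[Theorem 4]{dk}, there is an absolute constant $c$ such that, for $T=X^c$ and arbitrary $c_n$,
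\[
\sum_{\pi\in\Pi}\Big|\sum_{n\le T}c_n\gl_\pi(n)\Big|^2\ll T^{1+o(1)}\sum_{n\le T}|c_n|^2.
\]
Let $c_n$ be the common value of the $\gl_\pi(n)$ if $n$ is a product of $\lfloor\log T/\log y\rfloor$ distinct primes of $\mc P$, and $0$ otherwise. Then $\sum c_n^2\ge T^{1-1/A-o(1)}$. Hence $|\Pi|\le T^{1/A+o(1)}\le X^\e$ for large $A$. Each $\pi$ determines $E$ up to isogeny and quadratic twist (see the appendix to \cite{dk}), and so accounts for $O(1)$ values of $j$.
\end{proof}

\section{Non-Serre curves with no isogeny of degree $2$ or $3$.}\label{noisogeny}

We prove Proposition \ref{jcount} for types (b), (c) and (d). If $R_0>M$ then $R_0M\le X^{2/3}$, and Lemma \ref{trivial} suffices. So assume $R_0\le M$, and put
\[
Z=(M/R_0)^{1/3},\quad\text{so that}\quad R_0Z=X^{1/3},\quad R_0Z^2=M/Z=X^{2/3}/R_0\ge M^{2/3}.
\]
By \eqref{height} we have $h(j)\ll X\log X$.

\subsection{Type (d).}

The curve $X_{ns}^+(11)$ is an elliptic curve of rank one, so it contributes $O(X^{1/2+\e})$. The curve $X_{ns}^+(13)$ has finitely many rational points. For $\ell\ge17$ the genus is at least $6$, and both it and the degree of $j$ are of order $\ell^2$. If $\ell\le(\log X)^A$, then Proposition \ref{mumford} with $\pi=j/1728$ and Lemma \ref{rank} leave $\exp(\ell^{o(1)})\log X=X^{o(1)}$ points.

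Finally let $\ell>(\log X)^A$. The image modulo $\ell$ has order prime to $\ell$, so the Tate curve shows that $\ell\mid v_p(j)$ for all $p\mid M(j)$. Proposition \ref{modular} with $m=1$ gives $R_0^2X^{O(\e)}\le X^{2/3+O(\e)}$ values.

\subsection{Descent for types (b) and (c).}

Over each base curve in the table we fix a geometrically Galois cover $Y$, defined over $\Q$ and of genus zero, with group $G$. We also fix a Galois-stable set $\mc C$ of $\nu$ poles of $j$ on $Y$.
\begin{center}\small
\begin{tabular}{llll}
base & $G$ & branched at & $\mc C$\\ \hline
$X(1)$, type (b) & $S_3$ & $0,1728,\infty$ ($Y=X(2)$) & all $3$ poles\\
$X_{ns}^+(3)$ & $(\Z/2)^2$ & $3$ simple zeros of $j-1728$ & all $4$ poles\\
$X_0(5)$, $X_{ns}^+(5)$ & $\Z/2$ & $2$ simple zeros of $j-1728$ & all $4$ poles\\
$X_{S_4}(5)$, $X_0(7)$, $X_0(13)$ & $\Z/3$ & $2$ simple zeros of $j$ & $3$ over a rational cusp\\
$X_s^+(7)$, $X_{ns}^+(7)$, $X_9$ & $1$ & & $3$ conjugate cusps
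\end{tabular}
\end{center}
The zeros and cusps can be read off from the formulas for $j$ in \cite{zywina} and \cite{elkies}. The abelian covers descend to $\Q$ because they are determined by their branch data and the base has unbranched rational points. Let $\xi$ be a coordinate on $Y_{\overline\Q}$ with $0,1,\infty\in\mc C$. Choose $c_0$ so that all of these data have good reduction outside $c_0$.

A rational point of the base lifts to a rational point of the twist $Y^\tau$ of $Y$ by its fiber $\tau$. By Abhyankar's lemma, $\tau$ is unramified at $p\nmid c_0$ provided that the point meets each branch point with multiplicity divisible by the ramification index. Thus $\tau$ is unramified outside $c_0R(j)$. There are $O(R_0^{1+\e})$ pairs $(R(j),\tau)$, by Lemma \ref{trivial} if $G=S_3$, and by Kummer theory over a fixed field otherwise.

Fix such a pair $(R,\tau)$. Let $\mc A$ be the \'etale algebra of the subscheme $\mc C\subset Y^\tau$, and let $L$ be its splitting field. Our points have coordinates $\xi\in L$, with $h(\xi)\le X^2$ and with support dividing $M(j)$. We record four properties.
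\begin{itemize}
\item[(P1)] $|D_{\mc A}|\ll R^2$. Indeed, inertia at a prime $p\nmid c_0$ is tame and acts on $\mc C$ through $G$, so it has at least $\nu-2$ orbits.
\item[(P2)] At a prime $p$ of the support, the point meets the \'etale divisor $\mc C$ at a degree one prime $\p$ of $\mc A$, with a multiplicity $k_p$ dividing $v_p(j)$. The images $\p_a$ of $\p$ in $L$, for $a\in\mc C$, are coprime ideals with product $(p)$. We have $\gl_p=k_p\log p$, and the $p$-parts of $(\xi)$ and $(1-\xi)$ are $(\p_0/\p_\infty)^{k_p}$ and $(\p_1/\p_\infty)^{k_p}$.
\item[(P3)] There is an ideal $\mf r\mid R$, prime to $c_0$, with $\|\mf r\|\gg R^{1/3}$, modulo which $\xi$ takes $X^{o(1)}$ values. Indeed, the zeros of $j$ and $j-1728$ on $Y$ have order at most $3$. So at a place over $p\mid R$, $p\nmid c_0$, the point is within $p^{-1/3}$ of one of them.
\item[(P4)] For all but $O(\log X)$ primes $q$, the low points take at most $q+1$ values modulo $q$. Indeed, cross-ratios of rational points of $Y^\tau$ are rational. So all points lie in the image of $\PP^1(\Q)$ under the fractional linear map taking $0,1,\infty$ to three low points, and this map has height $O(\log X)$.
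\end{itemize}
Our aim is to bound the number of points by $(M/Z)X^{O(\e)}$, apart from one set which we count for all twists at once. Write $n$ for the support of a point, $p$ for its largest prime, $m=n/p$ and $k=k_p$. The points with $n=1$ are negligible by (F1).

\subsection{Points without a dominant prime.}

\begin{lemma}\label{nodominant}
All but $(M/Z)X^{O(\e)}$ points have $p>M/Z$, and are either low or satisfy $k\ge K$ and $\p_a\neq(1)$ for all $a\in\mc C$.
\end{lemma}
\begin{proof}
Consider first a high point. Write $n=n_sn_l$, separating the small and the large primes. By Proposition \ref{remove} we may discard the points with a removable divisor $F\ge n^{1/3}X^{-O(\e)}$. The total weight is at most $3+o(1)$, so by Lemma \ref{blocks} we may assume that $n_l$ is not removable. Then the places outside $n_l$ have weight less than $\e/10$, and $n_s$ is removable.

If a prime $p'\neq p$ of $n_l$ has weight at least $\e/10$, then $n_l/p'\ge n_l^{1/2}$ is removable too. As $\max(n_s,n_l^{1/2})\ge n^{1/3}$, such points have been discarded. Hence the places other than $p$ have total weight at most $1/10$. So $m$ is removable, and we may discard the points with $p\le M/Z$. By \eqref{first} every $\p_a$ is nontrivial, and $k\log p\ge h(\xi)$. Thus $k\ge K$.

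Next consider the low points with $p\le M/Z$. Write $n=n'n''$ with both factors at most $M/Z$: take $n'=p$ if $p\ge M^{1/3}$, and group the primes greedily otherwise. Restrict to $n'\le M'$ and $n''\le M''$, where $M'M''\ll M$ and $M',M''\le M/Z$. Factor $(\xi)=\mf a'\mf a''$, with $\mf a'$ supported on $n'$ and $\mf a''$ on $c_0n''$.

Fix representatives of the ideal classes of $L$ and a reduced basis of its unit lattice. For each principal ideal, fix a generator whose logarithmic vector projects into the fundamental parallelotope. If $\mf c$ represents the class of $\mf a''$, then $\xi$ is the product of the chosen generators of $\mf a'\mf c$ and $\mf a''\mf c^{-1}$ with a unit whose exponents are $O(\log X)$. Treat $1-\xi$ in the same way. By (F2) we obtain
\[
\xi=x'x'',\qquad1-\xi=y'y'',
\]
where $(x',y')$ and $(x'',y'')$ lie in fixed sets of sizes $M'X^{o(1)}$ and $M''X^{o(1)}$. The equation $x'x''+y'y''=1$ is an incidence between a point and a line in $\C^2$. By the complex Szemer\'edi--Trotter theorem \cite{toth}, there are at most $((M'M'')^{2/3}+M'+M'')X^{o(1)}$ incidences, which suffices.
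\end{proof}

\subsection{Points with a dominant prime.}

The remaining points have $m\le M(j)/p\le Z$. Take $K>n_0!$, with $n_0$ as in Lemma \ref{fermat}. Then the points with $k\le n_0!$ are low. For these we fix $k$, a range $P<p\le2P$, the integer $m\le M/P$, and all $\gl_{a,v}$ with $v\nmid p$, to within $1$ when $v$ is infinite. By (F2) there are $X^{o(1)}$ choices for each $m$. By (P4), every interval $[Q,2Q]$ with $Q\ge X^\e$ contains a prime $q\nmid c_0Rmk$ modulo which $\xi$ takes at most $q+1$ values. By (F1) we may ignore the points with $p=q$.

\textbf{Case 1}: $k=1$. Let $W\ge\log m$ be the sum of the $\gl_{q'}$ over the places $q'\neq p$. Then $3h(\xi)\le\log P+W+O(1)$. If two distinct points agree modulo $q$, then \eqref{liouville} gives
\[
\log q+W\le\tfrac23(\log P+W)+O(1).
\]
This is impossible for $Q=X^\e(1+P^{2/3}m^{-1/3})$. Summing $Q$ over $m$ gives $M^{2/3}X^{O(\e)}$ points.

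\textbf{Case 2}: $2\le k\le n_0!$. Fix the factor of $\mc A$ containing $\p$ and the ideal class of $\p$, in $O(R^{1+\e})$ ways by (P1). After $O(1)$ further choices for units modulo $k$-th powers, we may write
\[
\xi=\xi'x^k,\qquad1-\xi=(1-\xi')y^k,
\]
where $\xi'$ is one of the points. Here $x,y\in L$ are bounded at the infinite places, and
\[
(x)=\p_0\p'_\infty/\p_\infty\p'_0,\qquad(y)=\p_1\p'_\infty/\p_\infty\p'_1.
\]
Remove from $\mf r$ the primes dividing $k$. The curve $\xi'x^k+(1-\xi')y^k=1$ is smooth modulo $q\mf r$, and by (P3) the pair $(x,y)$ takes $qX^{o(1)}$ values modulo $q\mf r$.

Take three congruent pairs, and let $\Delta$ be the determinant of the rows $(x,y,1)$. Expanding in a local parameter shows that $\Delta$ is divisible by $(q\mf r)^3$. At the other primes it lies in $\p_\infty'^2/\p_0'\p_1'$ divided by the three ideals $\p_\infty$. Since $\|\p_a\|\asymp\|\p_a'\|$, it lies in an ideal $\mf d$ with $\|\mf d\|\gg q^3R/P$. It is bounded at the infinite places. Hence $\Delta=0$ if $Q=X^\e(1+P/R)^{1/3}$.

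Each residue class therefore lies on a line, and contains at most $k$ points. As $P\gg M/Z\ge R$, the total is
\[
\frac MP\cdot R\cdot\Big(\frac PR\Big)^{1/3}X^{O(\e)}\le M^{5/9}R_0^{4/9}X^{O(\e)}\le\frac MZX^{O(\e)}.
\]

\textbf{Case 3}: $k$ has a prime factor $\ell>(\log X)^A$. Apply Proposition \ref{modular} with $M(j)/p$ in place of $m$. For all $R$ and $\tau$ together, this gives $R_0^2Z^2X^{O(\e)}=X^{2/3+O(\e)}$ values of $j$.

\textbf{Case 4}: $k>n_0!$, and $k$ has no prime factor exceeding $(\log X)^A$. We fix $m$ and show that there are $RX^{O(\e)}$ points. This suffices, since $R_0Z\le M/Z$. Let $W(\xi)$ be the sum of the $\gl_q$ over the small primes $q\mid c_0m$.

\begin{lemma}\label{smallpart}
There is a constant $K'$ such that all but $RX^{O(\e)}$ of these points have $W(\xi)\le K'\log X$.
\end{lemma}
\begin{proof}
Low points satisfy the bound, so we may assume that every $\p_a$ is nontrivial. Restrict to $W\le W(\xi)\le2W$, with $W\ge K'\log X$. Round the $\gl_{a,v}$ over the small primes as in Proposition \ref{remove}, with total error $\theta W$, and fix the result $\gl^0$.

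Split the small primes into $O(1/\e)$ groups, each of product at most $X^{2\e}$. After relabelling $\mc C$ and changing the coordinate accordingly, the places over one group satisfy $\sum d_v\gl^0_{1,v}\gg\e W$. For these places put
\[
u_v=\frac{\e\log X}{W}(\gl^0_{1,v}+\log\kappa_v),
\]
and let $V$ be the set where $u_v>0$. For large $K'$ we have $\e^2\log X\ll\sum_Vd_vu_v\le2\e\log X$.

Apply Lemma \ref{box} to the primes $\p$ of $\mc A$, with $\rho=1/2$ and an integer $f\le X^{O(\e)}$, composed of primes of the group, such that $|f|_v\le\kappa_ve^{-u_v}$ on $V$. By (P1) there are $RX^{O(\e)}$ classes. By (F1) it is enough to show that no class contains $X^\e$ points with distinct $p$.

Suppose that one does. Set aside one of its points, with prime $\p'$. For each other point, dividing two conjugates of a generator of $\p/\p'$ gives $\ga\in L$ with
\[
(\ga)=\p_0\p'_\infty/\p_\infty\p'_0,\qquad h(\ga)\ll\log X,\qquad|\ga-1|_v\le\kappa_ve^{-u_v}\quad(v\in V).
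\]
These numbers are multiplicatively independent. Attach to each point the integer $k$, and the numbers $\log|\xi\ga^{-k}|_v$ for the $O(1)$ places $v$ which are infinite or lie over a large prime of $m$. All of these are $O(X^3)$. For a large constant $t$, there are therefore two sets $I\neq I'$ of $t$ points over which the sums of $k$ agree exactly, and the other sums agree to within $1$. Put
\[
\gamma=\prod_I\xi\Big/\prod_{I'}\xi,\qquad\delta=\prod_I\xi\ga^{-k}\Big/\prod_{I'}\xi\ga^{-k}.
\]
Then $\delta$ is a unit outside $c_0m$, and $h(\delta)\ll t\theta W+t$. Also $\gamma\neq1$, and $|\gamma-1|_v\le\kappa_ve^{-u_vW/\log X}$ on $V$. This contradicts Lemma \ref{logs} for small $\theta$ and large $K'$.
\end{proof}

Let $k_1$ be the least prime power exceeding $n_0$ which divides $k$. It is prime or at most $n_0^2$, so $k_1\le(\log X)^A$. We fix $k_1$ and the following data:
\begin{itemize}
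\item the valuations of $\xi$ and $1-\xi$ over the small primes, in $X^{o(1)}$ ways by Lemma \ref{smallpart} and (F2);
\item for each large $q\mid m$, the prime $\mf q$ of (P2) and the residue of $k_q$ modulo $k_1$;
\item the ideal class in $\mc A$ of $\prod\mf q^{\lfloor k_q/k_1\rfloor}$, the product being over the large primes of $n$, in $O(R^{1+\e})$ ways.
\end{itemize}
These determine $\xi$ and $1-\xi$ up to units and $k_1$-th powers. After $k_1^{O(1)}$ more choices, all points have the form $\xi=\xi'x^{k_1}$ with
\[
\xi'x^{k_1}+(1-\xi')y^{k_1}=1,
\]
where $\xi'$ is one of them. Lemma \ref{fermat} completes Case 4. Summing over the pairs $(R,\tau)$, we obtain Proposition \ref{jcount} for types (b) and (c), and so the upper bound in Theorem \ref{second}.

\section{Isogenies of degree $2$ and $3$.}\label{isogeny}

It remains to treat type (a). On $X_0(2)$ and $X_0(3)$ we have respectively
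\[
j-1728=\frac{(t+64)(t-8)^2}{t},\qquad j=\frac{(t+27)(t+3)^3}{t}.
\]
Let $e\in\{2,3\}$ be the degree, and write $t/64$ or $t/27$ as $b/c$ in lowest terms. Then the radical of $bc$ divides $6M(j)$, and
\begin{equation}\label{abc}
b+c=ua^e\neq0,
\end{equation}
where $u$ is free of $e$-th powers and composed of primes dividing $6R(j)$. There are $O(R_0^{1+\e})$ values of $u$. Since $R_0M^{3/4}\le X^{3/4}$, it suffices to show that each gives $M^{3/4}X^{O(\e)}$ pairs $(b,c)$.

Let $B$ and $B'$ be the products of the primes $p\ge5$ dividing $b$ and $c$. By the symmetry of \eqref{abc} we may assume $B'\le M^{1/2}$. We use section \ref{points}, with $\xi=(1+b/c)^{1/e}$, $\mc C=\mu_e\cup\{\infty\}$ and $c_0=6$. The support of $\xi$ is $BB'$.

\subsection{High points.}

Given $u$ and $B'$, there are $X^{o(1)}$ choices for $L=\Q(\mu_e,(u/c)^{1/e})$. The functions $\gl_{\infty,v}$ vanish over $B$. By \eqref{first}, $B$ has weight at most $2+o(1)$, and the other places have weight at least $1/2-o(1)$. So Lemma \ref{blocks} applies with $g=2$, and Proposition \ref{remove} bounds the number of high points by
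\[
X^{O(\e)}\sum_{B'\le M^{1/2}}(M/B')^{1/2}\le M^{3/4}X^{O(\e)}.
\]

\subsection{Low points.}

Here $|b|,|c|\le X^{4K}$. Let $I=\lceil4K/\e\rceil$. The primes whose exponent in $bc$ exceeds $I$ have product at most $X^{2\e}$. By (F2) we may fix their contributions $b'$ and $c'$, including the signs, in $X^{O(\e)}$ ways. Write
\[
b=b'\prod_{i\le I}x_i^i,\qquad c=c'\prod_{i\le I}x_{I+i}^i.
\]
The solutions are covered by $X^{o(1)}$ boxes $1\le x_i\le X_i$, with $X_i\ge X^{\e/I}$ and $Y:=\prod X_i\ll MX^{2\e}$. We show that a box contains $Y^{3/4}X^{o(1)}$ solutions, and omit factors $X^{o(1)}$ from now on.

Let $Q=Y^{1/4}$. Let $q$ run over the primes $q\equiv1\bmod6$ in $[Q,2Q]$, and let $\chi_q$ be a character of order $e$ modulo $q$. Put $f_q=\bar\chi_q(u)\chi_q(b+c)$ if $q\nmid bc$, and $f_q=0$ otherwise. At a solution, $f_q=1$ for all but $O(1)$ of the $q$. So the number of solutions is
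\begin{equation}\label{sieve}
\ll Q^{-2}\sum_{\mathbf x}\Big|\sum_qf_q\Big|^2\ll\frac YQ+Q^{-2}\sum_{q\neq q'}\Big|\sum_{\mathbf x}f_q\bar f_{q'}\Big|.
\end{equation}
Expanding in multiplicative characters gives $f_q=\sum_{\psi\bmod q}J_\psi\,\psi(b)(\chi_q\bar\psi)(c)$, where the normalized Jacobi sums $J_\psi$ are $O(Q^{-1/2})$. Put $\psi_i=\psi^i$ and $\psi_{I+i}=(\chi_q\bar\psi)^i$ for $i\le I$, and $S_i(\varphi)=\sum_{x\le X_i}\varphi(x)$. The last term of \eqref{sieve} is
\[
\ll Q^{-3}\sum_{q\neq q'}\sum_{\psi,\psi'}\prod_{i\le2I}|S_i(\psi_i\bar\psi_i')|.
\]
We must show that this multiple sum is $O(Q^2Y)$. Choose bounded positive integers $k_i$ with $Y^{1/2}\le X_i^{k_i}\le Y$. Then $1\le\sum1/k_i\le2$, so H\"older's inequality applies with the exponents $2k_i$. Call $\psi$ \emph{degenerate} if some $\psi_i$ is principal. There are $O(1)$ degenerate characters for each $q$.

The terms with both $\psi$ and $\psi'$ degenerate contribute $O(Q^2Y)$ trivially.

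If neither is degenerate, the characters $\psi_i\bar\psi_i'$ are primitive of conductor at most $4Q^2$, and each occurs $O(1)$ times. The multiplicative large sieve gives
\[
\sum|S_i|^{2k_i}\ll(Q^4+X_i^{k_i})X_i^{k_i}\ll Q^4X_i^{k_i}.
\]
There are $O(Q^4)$ terms, so they contribute $O(Q^4Y^{1/2})=O(Q^2Y)$.

If exactly one is degenerate, say $\psi$, fix $q$ and $\psi$ in $O(Q)$ ways. The large sieve over the $O(Q^2)$ pairs $(q',\psi')$ gives
\[
\sum|S_i|^{2k_i}\ll(Q^2+X_i^{k_i})X_i^{k_i}\ll X_i^{2k_i}.
\]
These terms contribute $O(Q\cdot Q^{2-\sum1/k_i}Y)=O(Q^2Y)$.

This proves Proposition \ref{jcount}, and with it the upper bound in Theorem \ref{main}.

\section{The exponents $3/4$ and $2/3$ are attained.}\label{lower}

For coprime positive integers $a$ and $b$, the curve
\[
y^2=x(x^2+ax-b)
\]
is semistable at the odd primes and has conductor $O(b(a^2+4b))$. Its image modulo $2$ has index at least $3$, so it is not a Serre curve. Its $j$-invariant is a rational function of degree $3$ in $a^2/b$. Taking $a\le\eta X^{1/4}$ and $b\le\eta X^{1/2}$, with a small constant $\eta>0$, gives the lower bound in Theorem \ref{main}.

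Next let $\theta_1,\theta_2,\theta_3$ be the roots of $x^3-3x-1$, indexed modulo $3$ so that $\sum\theta_i^2\theta_{i+1}=-6$. They generate the real subfield of $\Q(\mu_9)$. For coprime positive integers $a$ and $b$, put $H=a^2+ab+b^2$ and $F=a^3-3ab^2-b^3$, and consider
\[
E_{a,b}:\quad y^2=\prod_i(x-a\theta_i+b\theta_{i+1})=x^3-3Hx-(a^3+6a^2b+3ab^2-b^3).
\]
This curve has discriminant $(36F)^2$ and invariant $j=2304H^3/F^2$. Since $H$ and $F$ have no common prime other than $3$, its conductor is $O(|F|)$.

The field $\Q(E_{a,b}[2])$ is cubic, so there is no rational isogeny of degree $2$. It is contained in $\Q(E_{a,b}[9])$, so the image modulo $18$ has index at least $6$, and $E_{a,b}$ is not a Serre curve. The line with coordinate $a/b$ is a twist of $X(2)$, and its fiber product with $X_0(3)$ over the $j$-line is irreducible. By Hilbert's irreducibility theorem, the pairs for which $E_{a,b}$ has a rational isogeny of degree $3$ have density zero. Taking $a,b\le\eta X^{1/3}$ gives the lower bound in Theorem \ref{second}.

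\end{document}
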